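\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HFm}{\mathit{HF}^-}
\newcommand{\spinc}{\operatorname{spin}^c}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Exotic unknots in rational homology spheres and balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
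We construct a smooth $2$-sphere in a rational homology $4$-sphere which bounds a locally flat $3$-ball but no smooth one. Surgery on this sphere is not even smoothly $h$-cobordant to surgery on the unknot. We also construct infinitely many topologically unknotted spheres in a rational homology $4$-ball which are smoothly distinct, and which remain so after connected sum with topologically trivial knots in homotopy $4$-spheres. The first example is detected by Rokhlin's theorem and the others by Heegaard Floer homology.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A smoothly embedded $2$-sphere in the interior of a $4$-manifold is \emph{smoothly unknotted} if it bounds a smooth $3$-ball, and \emph{topologically unknotted} if it bounds a locally flat one. We call it an \emph{exotic unknot} if it has the second property but not the first. By work of Freedman, a sphere in $S^4$ is topologically unknotted exactly when its complement has fundamental group $\Z$ \cite[Theorem 11.7A]{FQ}. The smooth unknotting conjecture is the assertion that $S^4$ contains no exotic unknot.

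In larger manifolds, exotic unknots have been known for some time. One arises from a construction of Fintushel-Stern \cite{FS94}; see \cite[Section 6]{Malech}. Infinite families were produced by Torres \cite{Torres}, following work of Hoffman-Sunukjian on tori \cite{HS}; see also \cite{Benyahia}. These examples are detected by gauge theory, and their ambient manifolds have $b_2>0$.

Counterexamples to the unknotting conjecture and to the smooth Poincar\'e conjecture have very recently been announced \cite{OpenAIknot, OpenAIsphere}. We make no use of them, but they change what should be asked. A knot in $S^4$ can be placed in a small ball in any $4$-manifold, and one would like to know whether there are exotic unknots of any other kind when $b_2=0$. For a null-homologous sphere $S\subset X$, write
\[
X_S=(X-\nu S)\cup (S^1\times B^3)
\]
for the result of surgery on $S$. If $S$ is smoothly unknotted, then $X_S=X\#(S^1\times S^3)$. We consider the following two weak forms of the unknotting conjecture:

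\begin{question}\label{q:1.1}
Let $X$ be a compact, oriented, smooth $4$-manifold with $b_2(X)=0$, and let $S\subset X$ be a smooth sphere which is topologically unknotted.
\begin{enumerate}
\item If $X$ is closed, must $X_S$ be smoothly $h$-cobordant to $X\#(S^1\times S^3)$?
\item Must $S$ be contained in a smoothly embedded $4$-ball?
\end{enumerate}
\end{question}

The existence of an exotic unknot in $S^4$ does not by itself decide either part. For $X=S^4$, part (2) is trivial, while part (1) is the old problem of whether a smooth homotopy $S^1\times S^3$ can have nonzero Rokhlin invariant; see \cite{RS}. Rokhlin invariants of hypersurfaces detect the fake $\RP^4$ of Cappell-Shaneson \cite{CS}, but they have been harder to exploit in the orientable setting. Scharlemann \cite{Scharlemann} built a homotopy $(S^1\times S^3)\#(S^2\times S^2)$ with a cross-section of Rokhlin invariant one, which Akbulut later proved to be standard \cite{Akbulut}. More generally, Galvin showed that after one stabilization, the corresponding smoothing obstruction can always be removed by changing the homeomorphism \cite[Theorem 1.1]{Galvin}.

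In this paper, we show that both parts of Question~\ref{q:1.1} have a negative answer.

\subsection{Statement of results}\label{sec:1.1}

Our first example lies in a closed manifold:

\begin{theorem}\label{thm:1.2}
There is a smooth rational homology $4$-sphere $M$ containing an exotic unknot $S$. Moreover, $M_S$ is homeomorphic to $M\#(S^1\times S^3)$, but is not smoothly $h$-cobordant to $M'\#(S^1\times S^3)$ for any smooth $4$-manifold $M'$.
\end{theorem}

The only smooth obstruction used in the proof of Theorem~\ref{thm:1.2} is Rokhlin's theorem. If we allow a boundary, then Floer homology distinguishes infinitely many examples. By a \emph{topologically trivial pair} $(Q,K)$, we mean a smooth homotopy $4$-sphere $Q$ together with a smooth $2$-knot $K\subset Q$ such that $\pi_1(Q-K)\cong\Z$.

\begin{theorem}\label{thm:1.3}
There is a smooth rational homology $4$-ball $W$ containing smooth, topologically unknotted spheres $S_0,S_1,S_2,\dots$, with $S_0$ smoothly unknotted, whose exteriors are pairwise nondiffeomorphic. In fact, if $n\neq n'$, then the exteriors of
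\[
(W,S_n)\#(Q,K)\quad\text{and}\quad (W,S_{n'})\#(Q',K')
\]
are not diffeomorphic for any topologically trivial pairs $(Q,K)$ and $(Q',K')$.
\end{theorem}

Thus no exotic $4$-sphere, and no exotic unknot in $S^4$, accounts for the differences between the $S_n$. In particular:

\begin{corollary}\label{cor:1.4}
For $n>0$, the sphere $S_n$ is not contained in any smoothly embedded $4$-ball in $W$.
\end{corollary}

The two theorems come from a single construction. The Brieskorn sphere $\Sigma(2,3,7)$ bounds a rational homology ball $B$ with fundamental group $\Z/2$ \cite{FS84, Kawauchi}. Topologically, all of $\pi_1(B)$ is carried by a closed connected summand of $B$. Given an unknot in a manifold containing $B$, we can slide this summand around a meridian of the unknot. The result is a homeomorphism which carries the standard spanning ball to a new locally flat one. We then modify the manifold along a loop which avoids the new ball, but not the old one. The same modification makes the fundamental group freely indecomposable, and this rigidity is what allows us to apply our obstructions.

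The closest precedents for this approach are the work of Kreck-L\"uck-Teichner \cite{KLT} on $4$-manifolds which split topologically but not smoothly, and that of Ray-Ruberman \cite{RR} on the four-dimensional Dehn lemma. Ray and Ruberman use Rokhlin's theorem to find spheres in the \emph{boundary} of a $4$-manifold which bound properly embedded balls only topologically; their examples have $b_2\geq 2$. We borrow an $s$-cobordism argument from these papers in Lemma~\ref{lem:2.2}.

\begin{remark}\label{rem:1.5}
Both $M$ and $W$ have first homology $\Z/2\oplus\Z/2$. Our method does not apply to integral homology spheres, and we do not settle Question~\ref{q:1.1}(1) for $X=S^4$. See Section~\ref{sec:6.2}.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:2} collects the topological, group-theoretic, and Floer-theoretic ingredients. In Section~\ref{sec:3}, we construct the spheres and show that they are topologically unknotted. We prove Theorem~\ref{thm:1.2} in Section~\ref{sec:4}, and Theorem~\ref{thm:1.3} and Corollary~\ref{cor:1.4} in Section~\ref{sec:5}. Section~\ref{sec:6} contains further examples and some open problems.

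\section{Background}\label{sec:2}

Unless stated otherwise, manifolds are compact, oriented, and smooth. A \emph{homology sphere} is an integral homology $3$-sphere $Y$, and $\mu(Y)\in\Z/2$ is its Rokhlin invariant. We write $\Sigma$ for $\Sigma(2,3,7)$, oriented as the link of a singularity. Its Casson invariant is $-1$, and $\mu(\Sigma)=1$.

\subsection{A rational homology ball}\label{sec:2.1}

Fintushel and Stern showed that $\Sigma$ bounds a rational homology ball \cite{FS84}. We use the following description, which is a case of Kawauchi's construction \cite{Kawauchi}. Let
\[
A=\begin{pmatrix}1&1\\1&0\end{pmatrix},
\]
so that $\det A=-1$ and $A^2-I=A$. Let $N$ be the mapping torus of the orientation-preserving diffeomorphism $(x,s)\mapsto(Ax,-s)$ of $T^2\times[-1,1]$. Then $\partial N$ is the mapping torus of $A^2$. This is $0$-surgery on the figure-eight knot, and the section through $0\in T^2$ is the core of the surgery. We may thus attach a $2$-handle to $N$ along this section so that the new boundary is $(+1)$-surgery on the figure-eight knot, which is $\Sigma$ up to orientation. Denote the result by $B$, oriented so that $\partial B=\Sigma$.

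\begin{lemma}\label{lem:2.1}
The manifold $B$ is a rational homology ball with $\pi_1(B)\cong\Z/2$. The map $\pi_1(\Sigma)\to\pi_1(B)$ is trivial.
\end{lemma}

\begin{proof}
We have $\pi_1(N)=\Z^2\rtimes_A\langle t\rangle$, and the $2$-handle kills $t^2$. It therefore also kills $(A^2-I)\Z^2=\Z^2$, leaving $\Z/2$. Since $\partial B$ is connected, it follows that $b_1(B)=b_3(B)=0$. As $\chi(B)=1$, we obtain $b_2(B)=0$. The last claim holds because $\pi_1(\Sigma)$ is perfect.
\end{proof}

By Freedman's theorem, $\Sigma$ also bounds a contractible topological manifold $C$ \cite{Freedman}. Set
\[
P=B\cup_\Sigma -C.
\]
This is a closed topological manifold with $\pi_1(P)\cong\Z/2$. The proof of the next lemma follows \cite[Section 2]{RR} and \cite[Lemma 3.2]{KLT}.

\begin{lemma}\label{lem:2.2}
There is a homeomorphism $B\to C\# P$ which is the identity on the boundary.
\end{lemma}

\begin{proof}
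Let $\Sigma^\circ$ be the complement of an open $3$-ball in $\Sigma$, and consider a copy of $\Sigma^\circ\times I$ in the interior of a collar of $\partial B$. It has the same boundary as the contractible manifold $(-C)\natural C$. Let $B'$ be obtained from $B$ by replacing the former with the latter. Attaching a $3$-handle along the summing sphere turns a boundary sum into an interior connected sum, so this operation replaces the collar by $(-C)\# C$. Hence $B'=P\# C$.

The union of $\Sigma^\circ\times I$ and $(-C)\natural C$ along their boundaries is a simply connected homology $4$-sphere, and so is homeomorphic to $\partial B^5$ \cite{Freedman}. Gluing $B^5$ to $B\times[0,1]$ along $(\Sigma^\circ\times I)\times\{1\}$ gives a cobordism $H$ from $B$ to $B'$ which is a product on the boundary. By Lemma~\ref{lem:2.1} and van Kampen's theorem, the inclusions of $B$ and $B'$ into $H$ are isomorphisms on $\pi_1$. In the universal cover, $H_*(\widetilde H,\widetilde B)$ is the sum of two copies of $H_*(B^5,\Sigma^\circ\times I)=0$. By duality, $H_*(\widetilde H,\widetilde B')$ vanishes as well, so $H$ is an $h$-cobordism. The group $\Z/2$ is good and has trivial Whitehead group. Thus $H$ is a product by \cite[Theorem 7.1A]{FQ}.
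\end{proof}

\subsection{Modifying a manifold along a loop}\label{sec:2.2}

Let $E\subset S^4$ be the exterior of the spun trefoil, so that $\partial E=S^1\times S^2$. Its fundamental group is the trefoil group $G$. We denote the class of the meridian $S^1\times\{\mathrm{pt}\}$ by $\m\in G$.

\begin{definition}\label{def:2.3}
Let $\gamma$ be an oriented, framed loop in the interior of a $4$-manifold $V$. Using the framing to identify $\nu\gamma$ with $S^1\times B^3$, define
\[
V(\gamma)=(V-\nu\gamma)\cup_{S^1\times S^2}E.
\]
\end{definition}

The identity map of $S^1\times S^2$ extends to a map $E\to S^1\times B^3$, which is a homology equivalence by Alexander duality. We thus obtain a map $V(\gamma)\to V$ which is the identity on $V-\nu\gamma$ and is an isomorphism on integral homology and cohomology. We always use this map to identify these groups. If $\gamma$ has infinite order in $\pi_1(V)$, then van Kampen's theorem expresses $\pi_1(V(\gamma))$ as the amalgamated product
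\begin{equation}\label{eq:2.1}
\pi_1(V(\gamma))=\pi_1(V)*_{\gamma=\m}G.
\end{equation}

\subsection{Free products}\label{sec:2.3}

The fundamental group of our examples will be
\[
\Pi=\langle a,b\mid a^2,b^2\rangle *_{ab=\m}G.
\]
Its abelianization is $\Z/2\oplus\Z/2$, with basis $a$ and $b$. We need some standard facts about free products; see for example \cite[Chapter IV]{LS}. First, the Kurosh subgroup theorem implies that a freely indecomposable subgroup which is not infinite cyclic is conjugate into a factor. Second, different factors have trivially intersecting conjugates, and each factor $\Gamma_i$ is \emph{malnormal}: if $g\Gamma_ig^{-1}\cap\Gamma_i\neq1$, then $g\in\Gamma_i$.

\begin{lemma}\label{lem:2.4}
The group $\Pi$ is freely indecomposable.
\end{lemma}

\begin{proof}
Suppose $\Pi=\Gamma_1*\Gamma_2$. The group $G$ is not cyclic, and it is freely indecomposable since it has nontrivial center. After conjugating and relabeling the factors, we may thus assume $G\subset\Gamma_1$. Now $a\m a^{-1}=ba=\m^{-1}$, so $a\in\Gamma_1$ by malnormality. Then $b=a\m\in\Gamma_1$ as well, and $\Gamma_2=1$.
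\end{proof}

The following is classical, but we include the proof for convenience.

\begin{lemma}\label{lem:2.5}
Let $\Gamma$ and $\Gamma'$ each be the free product of a free group and finitely many copies of $\Pi$.
\begin{enumerate}
\item Every isomorphism $\theta\colon\Gamma\to\Gamma'$ takes each $\Pi$-factor onto a conjugate of a $\Pi$-factor.
\item After composition with an inner automorphism, every automorphism $\theta$ of $\Pi*\langle z\rangle$ satisfies $\theta(\Pi)=\Pi$ and $\theta(z)=gz^{\pm1}g'$ for some $g,g'\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_1$ be a $\Pi$-factor of $\Gamma$. Since $\Pi$ is freely indecomposable and not free, $\theta(\Pi_1)$ lies in a conjugate $\Pi_2$ of a $\Pi$-factor of $\Gamma'$. Likewise, $\theta^{-1}(\Pi_2)$ lies in a conjugate $\Pi_3$ of a $\Pi$-factor of $\Gamma$. Then $\Pi_1\subset\Pi_3$, which forces $\Pi_1=\Pi_3$. Hence $\theta(\Pi_1)=\Pi_2$.

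For (2), we may now assume $\theta(\Pi)=\Pi$. Put $w=\theta(z)$, so that our group is also the free product $\Pi*\langle w\rangle$. This remains true if $w$ is multiplied on either side by elements of $\Pi$, so we may assume that the reduced word for $w$ begins and ends with a letter $z^{\pm1}$. Let $\ell$ count the letters $z^{\pm1}$ in a reduced word. The element $w$ is not conjugate into $\Pi$, since it generates the quotient by the normal closure of $\Pi$. Cyclically reducing $w$ then shows that for each $r\neq0$, the reduced word for $w^r$ begins and ends with a letter $z^{\pm1}$, and $\ell(w^r)\geq\ell(w)$. Consequently, no letter $z^{\pm1}$ cancels between the terms of a product
\[
g_0w^{r_1}g_1\cdots w^{r_k}g_k
\]
with all $r_i\neq0$, all $g_i\in\Pi$, and $g_1,\dots,g_{k-1}\neq1$. Writing $z$ in this form gives $\ell(w)=1$.
\end{proof}

\subsection{Heegaard Floer homology}\label{sec:2.4}

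The material here is used only in Section~\ref{sec:5}. We work over $\F=\Z/2$. Let $Z$ be a rational homology ball whose boundary is a homology sphere $Y$, and let $\s$ be a $\spinc$-structure on $Z$. Puncturing $Z$ gives a cobordism from $S^3$ to $Y$. We write
\[
x(Z,\s)\in\HFm(Y)
\]
for the image of the generator of $\HFm(S^3)$ under the associated map \cite{OStriangles}. This class is natural under orientation-preserving diffeomorphisms \cite{JTZ, Zemke}. We use the following properties.
\begin{enumerate}
\item[(a)] The class $x(Z,\s)$ has grading $-2$, which is that of the generator of $\HFm(S^3)$, and it is not $U$-torsion \cite[Theorem 9.6]{OSgraded}.
\item[(b)] If $R$ is a rational homology cobordism from $Y$ to a homology sphere, then $x(Z\cup R,\s)=F_{R,\s|_R}(x(Z,\s|_Z))$ \cite[Theorem 3.4]{OStriangles}.
\item[(c)] We have $x(Z,\bar\s)=\iota_*x(Z,\s)$, where $\iota_*$ is the conjugation involution \cite[Theorem 3.6]{OStriangles}.
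\item[(d)] In grading $-2$, the group $\HFm(\Sigma)$ has a basis $v,w$ with $Uv=Uw$, and $\iota_*$ exchanges $v$ and $w$ \cite{HM, DM}.
\end{enumerate}
By (a), a twice-punctured rational homology $4$-sphere $X$ induces the identity on $\HFm(S^3)$ in every $\spinc$-structure. The composition law then gives
\begin{equation}\label{eq:2.2}
x(Z\# X,\s)=x(Z,\s|_Z).
\end{equation}

Property (d) underlies the Floer-theoretic proof that $\Sigma$ bounds no $\Z/2$-homology ball \cite{HM}. For us, its role is to show that the boundary of $B$ remembers the $\spinc$-structure on the interior.

\begin{lemma}\label{lem:2.6}
The four classes $x(B\natural B,\s)\in\HFm(\Sigma\#\Sigma)$ are pairwise distinct.
\end{lemma}

\begin{proof}
Since $H^2(B)\cong\Z/2$, there are two $\spinc$-structures on $B$. If $\s$ is one of them, then $x(B,\s)$ is $v$ or $w$ by (a) and (d), and $x(B,\bar\s)$ is the other by (c). Thus $x(B,\s)$ determines $\s$.

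Let $R$ be the cobordism from $\Sigma\#\Sigma$ to $\Sigma$ obtained by attaching a $3$-handle along the summing sphere and capping off the second copy of $\Sigma$ with $-B$. Then $(B\natural B)\cup R=B\#(B\cup-B)$. Fix a $\spinc$-structure $\mathfrak t$ on $R$. By (b) and \eqref{eq:2.2}, the map $F_{R,\mathfrak t}$ sends $x(B\natural B,\s_1\natural\s_2)$ to $x(B,\s_1)$. Hence the former class determines $\s_1$. The same argument applies to $\s_2$.
\end{proof}

\begin{lemma}\label{lem:2.7}
Let $Z$ be as above and $\gamma\subset Z$ be a framed loop. There is an $H^2$-equivariant identification of the $\spinc$-structures on $Z(\gamma)$ and $Z$ under which $x(Z(\gamma),\s)=x(Z,\s)$.
\end{lemma}

\begin{proof}
Let $E'$ denote either $E$ or $S^1\times B^3$. Then $H^2(E')=0$ and $H^1(E')\to H^1(S^1\times S^2)$ is onto. Thus $\spinc$-structures on $E'\cup(Z-\nu\gamma)$ correspond bijectively to those on $Z-\nu\gamma$ which are torsion on $S^1\times S^2$, and the composition law for this decomposition has a single term. It therefore suffices to show that the two choices of $E'$ define the same element of $\HFm(S^1\times S^2)$.

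These two elements have the same grading, since $\chi(E')=\sigma(E')=0$. Both are nonzero, since attaching a $2$-handle along a meridian turns the $2$-knot exterior $E'$ into $B^4$. As $\HFm(S^1\times S^2)$ has dimension at most one in each grading, they agree.
\end{proof}

\section{The Construction}\label{sec:3}

In this section, $V$ denotes either of the manifolds
\[
V_{\mathrm{cl}}=B\cup_\Sigma -B\quad\text{and}\quad V_\partial=B\natural B.
\]
These are a rational homology sphere and a rational homology ball, respectively. We describe them uniformly as follows. Start with $J=\Sigma\times[-1,1]$ and glue a copy $B_b$ of $B$ to $\Sigma\times\{1\}$. Attach a second copy $B_a$ to $\Sigma\times\{-1\}$, along the whole boundary in the case of $V_{\mathrm{cl}}$ and by boundary sum in the case of $V_\partial$.

Choose a smooth $3$-ball $\Delta\subset\Sigma\times\{0\}$, and let $\Sigma^\circ$ be the closure of its complement in $\Sigma\times\{0\}$. Then
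\[
O=\partial\Delta=\partial\Sigma^\circ
\]
is a smoothly unknotted sphere in $V$. Fix a basepoint in $\Sigma\times(-1,0)$. Let $a$ and $b$ be the generators of $\pi_1(B_a)$ and $\pi_1(B_b)$, joined to the basepoint by paths in $J-\Delta$. Let $u$ be the meridian of $O$ given by a loop in $J$ which passes upward through $\Delta$ and returns through $\Sigma^\circ$. By Lemma~\ref{lem:2.1}, loops in $J-\Delta$ are null-homotopic in $V-\Delta$, so the choices of paths do not matter. We have
\[
\pi_1(V)=\pi_1(V-\Delta)=\langle a,b\mid a^2,b^2\rangle\quad\text{and}\quad\pi_1(V-O)=\pi_1(V-\Delta)*\langle u\rangle.
\]

For $n\geq0$, choose an embedded loop $\gamma_n$ in the interior of $V-O$ representing
\[
a\,u^n\,b\,u^{-n},
\]
with $\gamma_0$ disjoint from $\Delta$. In $V$, each $\gamma_n$ represents $ab$. Since homotopic loops in a $4$-manifold are isotopic, $\gamma_n$ is isotopic in $V$ to $\gamma_0$. Fix a framing of $\gamma_0$ and transport it to $\gamma_n$ along such an isotopy. This gives a diffeomorphism $V(\gamma_n)\to V(\gamma_0)$.

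\begin{definition}\label{def:3.1}
Let $S_n\subset V(\gamma_0)$ be the image of $O\subset V(\gamma_n)$ under this diffeomorphism. We set
\[
M=V_{\mathrm{cl}}(\gamma_0)\quad\text{and}\quad W=V_\partial(\gamma_0).
\]
\end{definition}

By Section~\ref{sec:2.2}, $M$ is a rational homology sphere and $W$ is a rational homology ball with boundary $\Sigma\#\Sigma$. Both have fundamental group $\Pi$. The sphere $S_0$ is smoothly unknotted.

\begin{theorem}\label{thm:3.2}
In both $M$ and $W$, each $S_n$ is topologically unknotted.
\end{theorem}

\begin{proof}
Let $V'$ be the topological manifold obtained from $V$ by replacing $B_b$ with $C$. Lemma~\ref{lem:2.2} identifies $V$ with the connected sum of $V'$ and a suitably oriented copy of $P$, taken along a $4$-ball in $C$. In the corresponding free product decomposition of $\pi_1(V-O)$, the group $\pi_1(V'-O)$ is generated by $a$ and $u$, while $\pi_1(P)$ is generated by $b$.

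Push the summing ball once around a loop representing $u$, by an ambient isotopy of $V'$ supported away from $O$, the boundary, and the basepoint. Since $V'$ is orientable, the topological disk theorem allows us to arrange that the final map is the identity on the ball; see \cite[Chapter 8]{FQ}. Extending by the identity over the punctured $P$ gives a homeomorphism $h$ of $V$ which is the identity near $O$. For the appropriate direction of travel, its action on $\pi_1(V-O)$ is
\[
a\mapsto a,\qquad u\mapsto u,\qquad b\mapsto ubu^{-1}.
\]

Now $h^n(\Delta)$ is a locally flat ball bounded by $O$. The image of $\pi_1(V-h^n(\Delta))$ in $\pi_1(V-O)$ contains $h^n_*(ab)=au^nbu^{-n}$. As $V-h^n(\Delta)$ is open, this class is represented by a smoothly embedded loop disjoint from $h^n(\Delta)$, and such a loop is smoothly isotopic to $\gamma_n$ in $V-O$. We may thus assume that $\nu\gamma_n$ misses $h^n(\Delta)$, without changing the smooth pair $(V(\gamma_n),O)$. Then $h^n(\Delta)$ is a locally flat spanning ball for $O$ in $V(\gamma_n)$.
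\end{proof}

\section{The Rokhlin Obstruction}\label{sec:4}

We now turn to the closed case. If $Y$ is a hypersurface in a $4$-manifold $X$, write $X|Y$ for the result of cutting $X$ along $Y$.

\begin{definition}\label{def:4.1}
A \emph{neck} of a closed, connected $4$-manifold $X$ is a smoothly embedded, nonseparating homology sphere $Y\subset X$ such that $\pi_1(X|Y)\cong\Pi$ and both boundary components of $X|Y$ have trivial image in $\pi_1(X|Y)$.
\end{definition}

\begin{theorem}\label{thm:4.2}
Let $X_0$ and $X_1$ be closed $4$-manifolds with $b_2=0$, and let $Y_i$ be a neck of $X_i$. If $X_0$ and $X_1$ are smoothly $h$-cobordant, then $\mu(Y_0)=\mu(Y_1)$.
\end{theorem}

We first explain how this gives our closed example.

\begin{proof}[Proof of Theorem~\ref{thm:1.2}]
Let $S=S_1\subset M$. By Theorem~\ref{thm:3.2}, $S$ bounds a locally flat ball, which by construction is smooth near $S$. In $M_S$ this ball closes up to a locally flat, nonseparating $3$-sphere. Cutting along it and capping off recovers $M$. Hence $M_S$ is homeomorphic to $M\#(S^1\times S^3)$, and in particular $b_2(M_S)=0$.

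Next, identify $(M,S)$ with $(V_{\mathrm{cl}}(\gamma_1),O)$. The class $aubu^{-1}$ is represented by a loop which runs around $B_a$, crosses $\Sigma\times\{0\}$ through $\Delta$, runs around $B_b$, and returns through $\Delta$. After an isotopy in the complement of $O$, we may assume that $\gamma_1$ is this loop. Then $\gamma_1$ misses $\Sigma^\circ$, so $S$ bounds a smooth copy of $\Sigma^\circ$ in $M$. This closes up to a nonseparating copy of $\Sigma$ in $M_S$.

We claim that this copy of $\Sigma$ is a neck. The complement of a regular neighborhood of $\Sigma^\circ$ in $V_{\mathrm{cl}}$ is the boundary sum of the two halves of $V_{\mathrm{cl}}$ along $\Delta$. Its fundamental group is $\Z/2*\Z/2$, and $\gamma_1$ is the product of the two generators. The manifold $M_S|\Sigma$ is obtained from it by inserting $E$ along $\gamma_1$ and attaching a $3$-handle. Thus $\pi_1(M_S|\Sigma)\cong\Pi$ by \eqref{eq:2.1}. Both boundary components have trivial image in this group by Lemma~\ref{lem:2.1}, which proves the claim.

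Suppose $M_S$ were smoothly $h$-cobordant to $M'\#(S^1\times S^3)$. Then $\pi_1(M')*\Z\cong\Pi*\Z$. By Lemma~\ref{lem:2.4} and the uniqueness of free product decompositions, $\pi_1(M')\cong\Pi$. Hence $\{\mathrm{pt}\}\times S^3$ is a neck of $M'\#(S^1\times S^3)$. Theorem~\ref{thm:4.2} gives $\mu(\Sigma)=\mu(S^3)$, a contradiction. Taking $M'=M$ shows that $S$ is smoothly knotted.
\end{proof}

To prove Theorem~\ref{thm:4.2}, we find a spin cobordism of signature zero between the two necks. The signature is controlled by the following observation.

\begin{lemma}\label{lem:4.3}
Let $H$ be an oriented $5$-manifold, possibly noncompact, with $H_2(H;\Q)=0$. Suppose that $H=H_-\cup_Z H_+$ is split along a compact, properly embedded $4$-manifold $Z$ whose boundary is a union of homology spheres. Orient $Z$ as part of $\partial H_-$. Then $\sigma(Z)=0$.
\end{lemma}

\begin{proof}
We use rational coefficients. Let $K_\pm$ be the kernel of $H_2(Z)\to H_2(H_\pm)$. By the Mayer-Vietoris sequence, $H_2(Z)\to H_2(H_-)\oplus H_2(H_+)$ is onto, and therefore $H_2(Z)=K_-+K_+$.

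Each $K_\pm$ is isotropic. Indeed, if $\alpha,\beta\in K_\pm$, write $\alpha=\partial c$ with $c\in H_3(H_\pm,Z)$. Up to sign, $\alpha\cdot\beta$ is the intersection number in $H_\pm$ of $c$ with the image of $\beta$, and this image is zero. Since the intersection form of $Z$ is nondegenerate, an isotropic subspace has dimension at most $\min(b^+,b^-)$. Thus $b^++b^-\leq2\min(b^+,b^-)$, which gives $b^+=b^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4.2}]
Let $T=K(\Pi,1)\vee S^1$. This is an aspherical complex with fundamental group $\Pi*\langle z\rangle$. Fix a point $p\in S^1$ other than the wedge point.

Choose a map $X_i|Y_i\to K(\Pi,1)$ inducing an isomorphism on $\pi_1$. It is null-homotopic on each boundary component, so we may assume that it sends the boundary to the wedge point. Extend it over a product neighborhood of $Y_i$ by running the interval coordinate once around $S^1$. By van Kampen's theorem, the resulting map
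\[
f_i\colon X_i\to T
\]
is an isomorphism on $\pi_1$. It is transverse to $p$, with $f_i^{-1}(p)=Y_i$.

Let $H$ be a smooth $h$-cobordism from $X_0$ to $X_1$, and use it to identify their fundamental groups. By Lemma~\ref{lem:2.5}, up to conjugation the automorphism $(f_0)_*(f_1)_*^{-1}$ preserves $\Pi$ and sends $z$ to $gz^{\pm1}g'$. Such an automorphism is induced by a map $\varphi\colon T\to T$ for which $\varphi^{-1}(p)=\{p\}$ and which is a local diffeomorphism at $p$. Replacing $f_1$ by $\varphi\circ f_1$ does not change the preimage of $p$, so we may assume that $f_0$ and $f_1$ induce conjugate maps on $\pi_1$. As $T$ is aspherical, they then extend to a map $F\colon H\to T$. Make $F$ transverse to $p$ relative to $\partial H$, and put
\[
Z=F^{-1}(p).
\]
This is a smooth $4$-manifold with trivial normal bundle in $H$, whose boundary consists of $Y_0$ and $Y_1$.

We claim that $Z$ is spin. Every oriented $4$-manifold is $\spinc$, so $w_2(X_0)$ is the reduction of an integral class. Since $b_2(X_0)=0$, we have $H^2(X_0;\Z)=\Ext(H_1(X_0),\Z)$. Since $f_0$ is an isomorphism on $H_1$, every class in this group is pulled back from $T$. The inclusion $X_0\subset H$ is a homotopy equivalence, so $w_2(H)$ lies in the image of $F^*$. But $F$ is constant on $Z$, and hence $w_2(Z)=w_2(H)|_Z=0$.

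It remains to compute the signature. Let $\overline T$ be the infinite cyclic cover of $T$ obtained by killing $\Pi$, and let $\overline H$ and $\overline X_0$ be the induced covers. A lift of $p$ separates $\overline T$, so its preimage is a copy of $Z$ which splits $\overline H$ as in Lemma~\ref{lem:4.3}. The space $\overline X_0$ is a union of copies of $X_0|Y_0$ glued along homology spheres, and $H_2(X_0|Y_0)\cong H_2(X_0)$ by the Mayer-Vietoris sequence. It follows that
\[
H_2(\overline H;\Q)\cong H_2(\overline X_0;\Q)=0.
\]
Thus $\sigma(Z)=0$, and Rokhlin's theorem gives $\mu(Y_0)+\mu(Y_1)\equiv\sigma(Z)/8\equiv0\bmod2$.
\end{proof}

\section{The Floer Obstruction}\label{sec:5}

We distinguish the spheres $S_n\subset W$ by passing to cyclic branched covers. These have several boundary components. Floer homology assigns a subgroup of $H_1$ to each component, and we compare these subgroups with the free factors of $\pi_1$.

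Let $Z$ be a connected $4$-manifold with $b_1(Z)=b_2(Z)=0$, each of whose boundary components is a homology sphere bounding a rational homology ball. Fix a boundary component $Y$. A \emph{capping} of $(Z,Y)$ is a manifold $\widehat Z$ obtained by filling in all the other components with rational homology balls. Then $\widehat Z$ is a rational homology ball with boundary $Y$. The group $H^2(\widehat Z)$ is the direct sum of $H^2(Z)$ and the second cohomology groups of the caps, and
\[
H^2(Z)=\Ext(H_1(Z),\Z)=\Hom(H_1(Z),\Q/\Z).
\]

\begin{definition}\label{def:5.1}
A class $\eta\in H^2(Z)$ is \emph{invisible from $Y$} if $x(\widehat Z,\s+\eta)=x(\widehat Z,\s)$ for every capping $\widehat Z$ of $(Z,Y)$ and every $\spinc$-structure $\s$ on $\widehat Z$. Let $L(Y)\subset H_1(Z)$ be the annihilator of the classes invisible from $Y$.

Suppose in addition that $\pi_1(Z)$ is a free product of copies of $\Pi$. Two distinct boundary components $Y$ and $Y'$ are \emph{adjacent} if the image in $H_1(Z)$ of one of these factors meets both $L(Y)$ and $L(Y')$ nontrivially.
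\end{definition}

By Lemma~\ref{lem:2.5} and the naturality of $x$, orientation-preserving diffeomorphisms preserve adjacency.

\begin{theorem}\label{thm:5.2}
Let $(Q,K)$ be a topologically trivial pair, and let $Z$ be the $k$-fold cyclic branched cover of $(W,S_n)\#(Q,K)$. Label its boundary components $Y_j$, for $j\in\Z/k$, so that the deck transformation determined by the meridian $u$ takes $Y_j$ to $Y_{j+1}$. Then $Z$ satisfies the hypotheses of Definition~\ref{def:5.1}, and distinct components $Y_i$ and $Y_j$ are adjacent if and only if
\[
j-i\equiv\pm n\bmod k.
\]
\end{theorem}

Here the exterior of the sphere has first homology $(\Z/2)^2\oplus\Z$, and the cover is the one defined by the quotient of this group by its torsion.

\begin{proof}[Proof of Theorem~\ref{thm:1.3}]
The spheres $S_n$ are topologically unknotted by Theorem~\ref{thm:3.2}. Suppose that $f$ is a diffeomorphism between the exteriors of $(W,S_n)\#(Q,K)$ and $(W,S_{n'})\#(Q',K')$. It takes the boundary component $\Sigma\#\Sigma$ to itself. This manifold has nonzero Casson invariant, so $f$ preserves orientation. On the other boundary component, $f$ is isotopic to a composition of reflections in the factors of $S^1\times S^2$ and the Gluck twist $\tau$, and $\tau^2$ is isotopic to the identity \cite{Gluck, Hatcher}.

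Choose an even integer $k>n+n'$. Since $f$ acts by $\pm1$ on $H_1$ modulo torsion, it lifts to the $k$-fold cyclic covers of the exteriors, and the lift permutes the components $Y_j$ by a map $j\mapsto c\pm j$. The twist $\tau$ lifts to $\tau^k$. As $k$ is even, the lift of $f$ therefore extends over $D^2\times S^2$ to a diffeomorphism of the branched covers. Theorem~\ref{thm:5.2} now gives
\[
\{\pm n\}-\{0\}=\{\pm n'\}-\{0\}
\]
as subsets of $\Z/k$. Since $k>n+n'$, it follows that $n=n'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1.4}]
If $S_n$ lies in a smooth $4$-ball, then $(W,S_n)=(W,S_0)\#(S^4,K)$ for some $2$-knot $K$. As $S_n$ is topologically unknotted, we have $\Pi*\pi_1(S^4-K)\cong\Pi*\Z$. By Grushko's theorem, $\pi_1(S^4-K)$ is cyclic, so $(S^4,K)$ is a topologically trivial pair. Theorem~\ref{thm:1.3} then gives $n=0$.
\end{proof}

It remains to carry out the computation.

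\begin{proof}[Proof of Theorem~\ref{thm:5.2}]
The cyclic branched cover of $(Q,K)$ is simply connected and has Euler characteristic $2$. Summing with $(Q,K)$ thus changes $Z$ by connected sum with a homotopy $4$-sphere. By \eqref{eq:2.2}, this affects none of the data in Definition~\ref{def:5.1}. We may therefore assume that $Z$ is the branched cover of $(V_\partial(\gamma_n),O)$.

Cutting along $\Delta$ shows that the $k$-fold branched cover of $(V_\partial,O)$ is the interior connected sum
\[
Z'=V^0\# V^1\#\cdots\# V^{k-1}
\]
of $k$ copies of $V_\partial=B\natural B$, with $\partial V^j=Y_j$. Its fundamental group is the kernel of the map from $\langle a,b,u\mid a^2,b^2,u^k\rangle$ to $\Z/k$ which kills $a$ and $b$. This is the free product of the groups of order two generated by
\[
a_j=u^jau^{-j}\quad\text{and}\quad b_j=u^jbu^{-j},
\]
where $a_j$ and $b_j$ generate $\pi_1(V^j)$. The loop $\gamma_n$ has $k$ lifts, which represent the classes
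\[
u^j(au^nbu^{-n})u^{-j}=a_jb_{j+n}.
\]
The covering is trivial over $E$, since $G$ is normally generated by $\m$. Hence $Z$ is obtained from $Z'$ by inserting a copy of $E$ along each lift of $\gamma_n$.

It follows that $Z$ has the homology of $Z'$. In particular, $b_1(Z)=b_2(Z)=0$, and $H_1(Z)$ is the $\Z/2$-vector space with basis given by the $a_j$ and $b_j$. By \eqref{eq:2.1}, $\pi_1(Z)$ is the free product of the $k$ groups
\[
\langle a_j,b_{j+n}\rangle*_{a_jb_{j+n}=\m}G\cong\Pi.
\]
The image of the $j$th factor in $H_1(Z)$ is
\begin{equation}\label{eq:5.1}
\Lambda_j=\operatorname{span}(a_j,b_{j+n}).
\end{equation}

Now fix $j$ and a capping $\widehat Z$ of $(Z,Y_j)$. Attaching the same caps to $Z'$ gives the connected sum of $V^j$ with a rational homology $4$-sphere. Applying Lemma~\ref{lem:2.7} to each of the $k$ loops and then using \eqref{eq:2.2}, we obtain
\[
x(\widehat Z,\s)=x(V^j,\s|_{V^j}).
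\]
By Lemma~\ref{lem:2.6}, a class $\eta$ is thus invisible from $Y_j$ exactly when its component in $H^2(V^j)$ vanishes. Therefore
\begin{equation}\label{eq:5.2}
L(Y_j)=\operatorname{span}(a_j,b_j).
\end{equation}
Comparing \eqref{eq:5.1} and \eqref{eq:5.2}, we see that $\Lambda_i$ meets $L(Y_j)$ nontrivially if and only if $j=i$ or $j=i+n$. The theorem follows.
\end{proof}

\section{Examples and Further Discussion}\label{sec:6}

\subsection{Related examples}\label{sec:6.1}

The proof of Theorem~\ref{thm:1.2} uses only that $B$ is a rational homology ball with $\pi_1(B)\cong\Z/2$, whose boundary is a homology sphere of Rokhlin invariant one. There are many such balls. The $0$-surgery on any strongly negative amphichiral knot bounds a twisted $I$-bundle \cite{Kawauchi}. Attaching a $2$-handle along a meridian, as in Section~\ref{sec:2.1}, gives a rational homology ball with fundamental group $\Z/2$ bounded by $(+1)$-surgery on the knot. The Rokhlin invariant of this surgery is the Arf invariant. Hence every strongly negative amphichiral knot of Arf invariant one gives an example as in Theorem~\ref{thm:1.2}.

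The same argument gives an example with $b_2=0$ of the failure of the smooth Kneser conjecture; compare \cite{KLT}.

\begin{corollary}\label{cor:6.1}
The rational homology sphere $V_{\mathrm{cl}}$ is homeomorphic to $P\#-P$, but is not a smooth connected sum of two manifolds with nontrivial fundamental groups.
\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{lem:2.2}, since $C\cup-C$ is homeomorphic to $S^4$. Suppose there were such a smooth splitting. Both summands would then have fundamental group $\Z/2$. Let $T$ consist of two copies of $\RP^\infty$ joined by an arc with midpoint $p$. There are two maps $V_{\mathrm{cl}}\to T$, each an isomorphism on $\pi_1$ and transverse to $p$, for which the preimages of $p$ are $\Sigma$ and the summing $S^3$. The outer automorphism group of $\Z/2*\Z/2$ is generated by the exchange of the factors. After possibly reflecting $T$, the two maps are thus homotopic. As in the proof of Theorem~\ref{thm:4.2}, the preimage of $p$ under a generic homotopy is a spin manifold bounded by $\Sigma$ and $S^3$. It has signature zero by Lemma~\ref{lem:4.3}, applied to $V_{\mathrm{cl}}\times I$. This contradicts $\mu(\Sigma)=1$.
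\end{proof}

\subsection{Limits of the method}\label{sec:6.2}

The obstruction of Theorem~\ref{thm:4.2} is unstable. By Gompf's theorem \cite{Gompf}, the manifolds $M_S$ and $M\#(S^1\times S^3)$ become diffeomorphic after connected sum with enough copies of $S^2\times S^2$. The hypothesis $b_2=0$ therefore cannot be dropped.

Torsion in $H_1$ is also essential to our construction, since a homology sphere of Rokhlin invariant one bounds no integral homology ball. We do not know the answer to either part of Question~\ref{q:1.1} for general integral homology $4$-spheres.

Finally, our two obstructions do not combine in the closed case. The argument of Section~\ref{sec:5} needs a boundary, and we do not know whether the spheres $S_n\subset M$ are pairwise distinct. Nor have we shown that $S_1\subset M$ lies in no smooth $4$-ball. If it did lie in one, then by Theorem~\ref{thm:1.2} the resulting knot would give a negative answer to Question~\ref{q:1.1}(1) in $S^4$ itself.

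\end{document}
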